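\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\1}{\mathbf 1}

\begin{document}

\title[Strichartz estimates without curvature assumptions]{Strichartz estimates for the Schr\"odinger equation on compact manifolds without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lossless Strichartz estimates of Huang and Sogge, for frequency $\la$ and time intervals of length $\la^{-1}\log\la$, hold for all admissible pairs $(p,q)$ on compact manifolds without conjugate points. For $p>2$ we obtain a logarithmic gain over the estimates of Burq, G\'erard and Tzvetkov on \emph{every} compact manifold. Both results come from a comparison with the Schr\"odinger equation linearized along geodesics. We also construct smooth metrics for which the loss of $1/p$ derivatives cannot be lowered for any admissible pair, so that no power gain is possible in general.
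\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to remove the curvature hypothesis from the Strichartz estimates of Huang and Sogge \cite{HS}, and to find out what kind of gain survives when nothing is assumed about the metric.

We begin with the universal estimates. Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, of dimension $d\ge2$. Put $P=\sqrt{-\Delta_g}$ and $u=e^{-it\Delta_g}f$. A pair $(p,q)$ is \emph{admissible} if
\[
d(\tfrac12-\tfrac1q)=\tfrac2p,\qquad 2\le p<\infty,\quad q<\infty .
\]
For such pairs Burq, G\'erard and Tzvetkov \cite{BGT} proved
\begin{equation}\label{bgt}
\|u\|_{L^p_tL^q_x(M\times[0,1])}\lesssim\|f\|_{H^{1/p}(M)}.
\end{equation}
Fix a Littlewood--Paley function $\beta\in C_0^\infty((1/2,2))$ with $0\le\beta\le1=\beta(1)$, and let
\[
\cC(\la,T)=\bigl\|e^{-it\Delta_g}\beta(P/\la)\bigr\|_{L^2(M)\to L^p_tL^q_x(M\times[0,T/\la])}.
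\]
The estimate \eqref{bgt} comes from the bound $\cC(\la,1)\lesssim1$, which also gives $\cC(\la,T)\lesssim T^{1/p}$. At the endpoint $p=2$, zonal harmonics on the sphere saturate \eqref{bgt}. To our knowledge, it has not been decided whether \eqref{bgt} can be improved on general manifolds when $p>2$; see the remarks in \cite{BSS}.

Refining their work with Blair \cite{BHS}, Huang and Sogge \cite{HS} showed that $\cC(\la,\log\la)\lesssim1$ if the sectional curvatures are nonpositive. Under the same hypothesis this was extended to noncompact manifolds in \cite{HSTZ} and to inhomogeneous estimates in \cite{HQ}. Our first result dispenses with the sign of the curvature.

\begin{theorem}\label{thm1}
Suppose that $M$ has no conjugate points. Then for all admissible pairs, including the endpoint, $\cC(\la,\log\la)\lesssim1$ for $\la\gg1$, and
\begin{equation}\label{gain1}
\|u\|_{L^p_tL^q_x(M\times[0,1])}\lesssim\bigl\|(I+P)^{1/p}(\log(2I+P))^{-1/p}f\bigr\|_{L^2(M)}.
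\end{equation}
\end{theorem}

Such metrics may have open regions of positive curvature \cite{Gul}. According to \cite{OAI}, they also exist on a three-manifold which carries no nonpositively curved metric.

Away from the endpoint, a logarithmic gain requires no hypothesis at all.

\begin{theorem}\label{thm2}
Let $M$ be any compact manifold and let $(p,q)$ be admissible with $p>2$. Then
\begin{equation}\label{univ}
\cC(\la,T)\lesssim T^{\frac1p-\frac1{dp}},\qquad 1\le T\le\log\la,
\end{equation}
and
\begin{equation}\label{gain2}
\|u\|_{L^p_tL^q_x(M\times[0,1])}\lesssim\bigl\|(I+P)^{1/p}(\log(2I+P))^{-\frac1{dp}}f\bigr\|_{L^2(M)}.
\end{equation}
On the round sphere the power of $T$ in \eqref{univ} cannot be lowered.
\end{theorem}

Thus \eqref{bgt} is never saturated when $p>2$. One might then hope that the logarithm in \eqref{gain2} could be replaced by a power. This is false.

\begin{theorem}\label{thm3}
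Every compact manifold of dimension $d\ge2$ carries a $C^\infty$ metric for which the estimate
\[
\|u\|_{L^p_tL^q_x(M\times[0,1])}\lesssim\|f\|_{H^\mu(M)}
\]
fails for every admissible pair $(p,q)$ and every $\mu<1/p$. On $\mathbb T^d$ the metric can be taken arbitrarily close to a flat one in the $C^\infty$ topology.
\end{theorem}

In particular, \eqref{univ} does not extend to $T\le\la^\e$ for any $\e>0$.

To pass from the dyadic bounds to \eqref{gain1} and \eqref{gain2}, cover $[0,1]$ by about $\la/\log\la$ intervals of length $\la^{-1}\log\la$, and then use Littlewood--Paley theory and Minkowski's inequality as in \cite{BGT,HS}. The dyadic bounds, in turn, come from a comparison theorem.

Let $\gamma$ be a unit speed geodesic, with a parallel orthonormal frame whose last vector is $\dot\gamma$. Let $\cR(t)$ be the matrix of $X\mapsto R(X,\dot\gamma)\dot\gamma$ in this frame, so that Jacobi fields solve $J''+\cR J=0$. Consider the oscillator
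\begin{equation}\label{model}
i\partial_tv=-\tfrac12\Delta_zv+\tfrac12\langle\cR(t)z,z\rangle v,\qquad z\in\R^d,
\end{equation}
and put
\[
\cS(T)=\sup_\gamma\ \sup_{\|v(0)\|_2=1}\|v\|_{L^p_tL^q_z(\R^d\times[0,T])}.
\]
Also let $\Lambda(T)=T+\sup(|J(t)|+|J'(t)|)$. The supremum is over $|t|\le T$ and all Jacobi fields along unit speed geodesics with $|J(0)|+|J'(0)|\le1$.

\begin{theorem}\label{thm4}
Let $(p,q)$ be admissible, and assume that $p>2$ or that $M$ has no conjugate points. There is an $\eta>0$ such that
\begin{equation}\label{upper}
\cC(\la,T)\lesssim\cS(T)\qquad\text{if }\ T\ge1\ \text{ and }\ \Lambda(T)\le\la^\eta .
\end{equation}
Conversely, $\liminf_{\la\to\infty}\cC(\la,T)\ge\frac12\cS(T)$ for each fixed $T$.
\end{theorem}

We always have $\Lambda(T)\le Ce^{CT}$, so $T=c\log\la$ is allowed for small $c>0$. Constant factors in $T$ are harmless, since $\cC^p$ and $\cS^p$ are subadditive in $T$. Theorems \ref{thm1} and \ref{thm2} therefore follow from Theorem \ref{thm4} and the next result.

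\begin{proposition}\label{modelprop}
Let $(p,q)$ be admissible and $T\ge1$. If $M$ has no conjugate points, then $\cS(T)\lesssim1$. On any compact manifold $\cS(T)\lesssim T^{\frac1p-\frac1{dp}}$, and on the round sphere the reverse inequality also holds.
\end{proposition}

Theorem \ref{thm4} has two further consequences. For $p>2$ it identifies the exact hypothesis for the Huang--Sogge bound: $\cC(\la,\log\la)\lesssim1$ if and only if $\sup_T\cS(T)<\infty$. Also, if Jacobi fields grow at most polynomially, then $T$ may be a small power of $\la$, and the gains in Theorems \ref{thm1} and \ref{thm2} become powers. For rectangular tori, lossless estimates on such intervals are due to Quinn \cite{Q}.

Two questions are left open. We do not know the best power of the logarithm in \eqref{gain2}. Nor do we go beyond the logarithm in \eqref{gain1} for general negatively curved manifolds; as explained in \cite{HS}, lossless endpoint bounds on longer intervals would improve B\'erard's sup-norm estimate \cite{Ber}.

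Let us describe the ideas and their sources. The use of Lee's bilinear theorem \cite{Lee} to reduce matters to microlocal pieces, and the height decomposition at the endpoint, are taken from \cite{BHS,HS}; the latter goes back to Bourgain \cite{B91}. We replace their Whitney decomposition by finitely many steps of the Bourgain--Guth argument \cite{BG}. We also remove concentrated pieces from the data, as in the theory of refined Strichartz inequalities \cite{B98,BV,Jao}. What lets us pass through conjugate points is that a solution concentrated below the scale $\la^{-1/2}$ contains a range of \emph{speeds}, so that it cannot concentrate again before the Ehrenfest time.

The closest recent work concerns spectral projections. Blair \cite{Bl} used Gaussian beams and the linearized flow to bound microlocal Kakeya--Nikodym norms, including over polynomial times. Zhang \cite{Zh} proved sharp logarithmic spectral projection bounds on products and on manifolds without conjugate points. He controls Jacobi determinants by fractional integration in time, and by a two-time bound through conjugate points. The two upper bounds in Proposition \ref{modelprop} are the counterparts of these for \eqref{model}.

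Section 2 contains the main arguments for Theorem \ref{thm4}. The bilinear estimates and the long-time estimates used there are proved in Sections 3 and 4. Proposition \ref{modelprop} is proved in Section 5, and Theorem \ref{thm3} in Section 6, which is independent of the rest.

\section{Main arguments}

Put
\[
h=\la^{-1},\qquad U(t)=e^{ith\Delta_g/2},\qquad S(t)=U(t)\beta(hP),\qquad \|u\|_{X(J)}=h^{1/p}\|u\|_{L^p_tL^q_x(M\times J)}.
\]
Complex conjugation and a change of the time variable give $\cC(\la,T)=2^{-1/p}\|S\|_{L^2\to X([0,2T])}$. Thus the local estimate of \cite{BGT} reads
\begin{equation}\label{local}
\|Sf\|_{X(J)}\lesssim\|f\|_2,\qquad |J|\le1,
\end{equation}
and \eqref{upper} will follow from
\begin{equation}\label{goal}
\|Sf\|_{X([0,T])}\lesssim\cS(T),\qquad\|f\|_2\le1 .
\end{equation}

Multiplying $g$ by a constant only rescales $\la$ and $T$. We may therefore assume that the injectivity radius is large, and that in normal coordinates on large balls $g$ is as close to the Euclidean metric in $C^{10}$ as we wish.

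Let $\Phi_t$ be the Hamilton flow of $|\xi|_g^2/2$ on $T^*M$. Let $\Lambda\ge T$ bound the Lipschitz constants of $\Phi_t$, $|t|\le10T$, on the bounded region where we work. A fixed power of $\Lambda(T)$ will do, so after renaming $\eta$ we may assume
\[
T\le\Lambda\le h^{-\eta}.
\]
The number $\eta$ is chosen last, and is small compared with all other parameters.

\medskip\noindent{\bf 2.1. Microlocal tools.}
For $0\le\delta<1/2$, let $S_\delta$ consist of the symbols supported in a fixed compact set with $|\partial^\alpha a|\le C_\alpha h^{-\delta|\alpha|}$. Let $\Psi_\delta$ consist of the operators $A=\Op(a)+O(h^\infty)$, $a\in S_\delta$. We say that $A$ is \emph{microsupported} in $K\subset T^*M$ if $a$ can be taken to be supported in $K$. We shall use the following standard facts, which hold uniformly for bounded families \cite{Zw}, \cite[\S3]{DG}.

\begin{itemize}
\item $\Psi_\delta$ is closed under adjoints and products, a product is microsupported in the intersection of the microsupports, and $\beta(hP)\in\Psi_0$.
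\item Operators in $\Psi_\delta$ are bounded on $L^2$, and $\|I-\Op(a)\|\le1+O(h^{1/2-\delta})$ if $0\le a\le1$.
\item (Egorov) For $|t|\le1$, $U(t)AU(-t)\in\Psi_\delta$ is microsupported in $\Phi_tK$.
\item The kernel $A(x,y)$ is $O(h^\infty)$ unless $x$ and $y$ lie in the projection of $K$. If the fibers of $K$ have diameter $O(\theta)$, $\theta\ge h^\delta$, then
\begin{equation}\label{kernel}
\begin{gathered}
|A(x,y)|\le C_N(\theta/h)^d\bigl(1+h^{\delta-1}d_g(x,y)\bigr)^{-N},\\
\|A\|_{2\to\infty}+\|A\|_{1\to2}\lesssim(\theta/h)^{d/2}.
\end{gathered}
\end{equation}
\end{itemize}

By a \emph{partition at scale $h^\delta$} we mean a family $A_\nu=\Op(a_\nu)$, bounded in $\Psi_\delta$, such that $\sum a_\nu=1$ near $\{1/2\le|\xi|\le2\}$ and $a_\nu$ is supported in a ball $K_\nu$ of radius $O(h^\delta)$, the centers being $h^\delta$-separated. Then $\sum A_\nu^*A_\nu\in\Psi_\delta$, so
\begin{equation}\label{orth}
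\sum_\nu\|A_\nu f\|_2^2\lesssim\|f\|_2^2 .
\end{equation}

To measure concentration, let
\[
\cN_\rho(u,J)=h+\sup_{t\in J,\,x\in M}\|u(t)\|_{L^2(B(x,\rho))},\qquad q_0=\tfrac{2(d+2)}d,\qquad q_1=\tfrac{2(d+3)}{d+1}<q_0 .
\]
The bilinear input is the following.

\begin{proposition}\label{locprop}
Let $0<\delta<1/2$ and $\e>0$, and let $J$ be a unit interval. There is a bounded family $B_\alpha(t)\in\Psi_\delta$, $t\in J$, whose microsupports have fibers of diameter $O(h^\delta)$, with $\sum_\alpha\|B_\alpha(t)v\|_2^2\lesssim\|v\|_2^2$, such that the following holds. If $u=Sf$ and $\|f\|_2\le1$, then on $M\times J$
\begin{equation}\label{split}
|u|\le C\mathcal M+w,\qquad\mathcal M=\max_\alpha|B_\alpha(t)u(t)|,\qquad0\le w\le|u|,
\end{equation}
where
\begin{equation}\label{broad}
\|w\|_{L^{q_0}(M\times J)}\lesssim h^{-\frac1{q_0}-\e}\,\cN_\rho(u,J)^{1-q_1/q_0},\qquad\rho=h^{1-\delta-\e}.
\end{equation}
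\end{proposition}

We note a consequence. Take $\delta=1/2-\e$, so that $\rho=h^{1/2}$. By \eqref{kernel}, $\mathcal M\lesssim h^{(\delta-1)d/2}\cN_\rho$. Therefore
\[
\iint\mathcal M^{q_0}\le\|\mathcal M\|_\infty^{4/d}\sum_\alpha\iint|B_\alpha u|^2\lesssim h^{-1-2\e}\cN_\rho^{4/d}.
\]
Combine this with \eqref{broad}. If $p>2$, we can then use H\"older's inequality together with the $L^\infty_tL^2_x$ bound, or with \eqref{local} for a pair with larger $q$. This gives a $\kappa=\kappa(d,q)>0$ such that for all $\e>0$
\begin{equation}\label{refined}
\|Sf\|_{X(J)}\lesssim_\e h^{-\e}\,\cN_{h^{1/2}}(Sf,J)^{\kappa},\qquad\|f\|_2\le1,\quad p>2.
\end{equation}

We also need four long-time estimates. In each of them $\eta$ is assumed to be small enough, and $\chi\in C_0^\infty((1/2,2))$ is fixed. From now on
\[
\sigma=1/30,\qquad\rho_0=h^{1/2+\sigma}.
\]

\begin{lemma}\label{prop}
Let $A\in\Psi_\delta$ be microsupported in $K$, let $|t|\le T$, and let $b\in S_\delta$. If $b=1$ on the $h^\delta$-neighborhood of $\Phi_tK$, then $(I-\Op(b))U(t)A=O(h^\infty)$. If $b=0$ there, then $\Op(b)U(t)A=O(h^\infty)$.
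\end{lemma}

\begin{lemma}\label{refocus}
On any compact manifold, for $1\le|t|\le T$ and $x_0,x_1\in M$,
\[
\bigl\|\1_{B(x_1,h^{1/2})}\,U(t)\chi(hP)\,\1_{B(x_0,\rho_0)}\bigr\|_{2\to2}\lesssim h^{\sigma/4}.
\]
\end{lemma}

\begin{lemma}\label{disp}
If $M$ has no conjugate points and $b>0$, then $\|U(t)\chi(hP)\|_{1\to\infty}\lesssim h^{-d/2-b}$ for $1\le|t|\le T$.
\end{lemma}

\begin{lemma}\label{beam}
If $A_\nu$ is a partition at scale $h^{1/2-3\sigma}$, then
\[
\|SA_\nu f\|_{X([0,T])}\lesssim\cS(T)\|A_\nu f\|_2+O(h^\infty)\|f\|_2 .
\]
\end{lemma}

Let us show how these results give \eqref{goal}. Let $I_j=[2j,2j+1]\subset[0,T]$ and $I=\bigcup_jI_j$. By time translation it suffices to estimate $\|Sf\|_{X(I)}$. Note that distinct $I_j$ are at distance at least one, and that $\cS(T)\gtrsim1$.

\medskip\noindent{\bf 2.2. Removing the concentrated pieces.}
Let $\mathcal D_j$ be the set of functions $S(s)^*\phi$, where $s\in I_j$, $\|\phi\|_2\le1$, and $\phi$ is supported in a ball of radius $\rho_0$. Then
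\begin{equation}\label{dict}
\cN_{\rho_0}(Sf,I_j)=h+\sup_{\varphi\in\mathcal D_j}|\langle f,\varphi\rangle| .
\end{equation}
We claim that there is an $\e_0=\e_0(d,q)>0$ such that
\begin{equation}\label{far}
|\langle\varphi,\varphi'\rangle|+\|S\varphi\|_{X(I_j)}\lesssim h^{\e_0},\qquad\varphi\in\mathcal D_k,\quad\varphi'\in\mathcal D_j,\quad j\ne k .
\end{equation}
Indeed, $S(t)\varphi=U(t-s)\beta^2(hP)\phi$, so Lemma \ref{refocus} gives $\cN_{h^{1/2}}(S\varphi,I_j)\lesssim h^{\sigma/4}$. This bounds the first term, and by \eqref{refined} it bounds the second when $p>2$. If $p=2$, then $M$ has no conjugate points, $1-2/q=2/d$ and $\|\phi\|_{q'}\lesssim\rho_0$. Interpolating Lemma \ref{disp} with the $L^2$ bound gives
\[
\|S\varphi\|_{X(I_j)}\lesssim h^{1/2}h^{-1-2b/d}\rho_0=h^{\sigma-2b/d},
\]
which suffices if $b$ is small.

Put $\e_1=\e_0/4$ and start with $f^0=f$. If some $\varphi_i\in\bigcup_j\mathcal D_j$ has $c_i=\langle f^i,\varphi_i\rangle$ with $|c_i|>h^{\e_1}$, set $f^{i+1}=f^i-c_i\varphi_i$. Since $\|\varphi_i\|_2\le1$, we have $\|f^{i+1}\|_2^2\le\|f^i\|_2^2-|c_i|^2$. So the process stops, and $\sum|c_i|\le h^{-\e_1}\sum|c_i|^2\le h^{-\e_1}$. Collecting the terms which come from each $\mathcal D_j$, and using \eqref{dict}, we get
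\begin{equation}\label{decomp}
f=f^\flat+\sum_jF_j,\qquad\|f^\flat\|_2\le1,\qquad\cN_{\rho_0}(Sf^\flat,I_j)\le2h^{\e_1}\ \text{ for all }j .
\end{equation}
By \eqref{far}, $\sum_{j\ne k}|\langle F_j,F_k\rangle|\lesssim h^{\e_0-2\e_1}$. As $\|\sum F_j\|_2\le2$, it follows that $\sum\|F_j\|_2^2\lesssim1$. Also, by \eqref{local} and \eqref{far},
\[
\Bigl\|S\sum_kF_k\Bigr\|_{X(I_j)}\lesssim\|F_j\|_2+h^{\e_0-\e_1}.
\]
We take the $\ell^p$ norm in $j$. Since $p\ge2$ and $T\le h^{-\eta}$, we obtain $\|S\sum F_k\|_{X(I)}\lesssim1$.

\medskip\noindent{\bf 2.3. Estimates for the remainder.}
It remains to treat $u=Sf^\flat$. Apply Proposition \ref{locprop} on each $I_j$, with $\delta=1/2-2\sigma$ and a small $\e\le\sigma$. Then $\rho\le\rho_0$, so by \eqref{broad} and \eqref{decomp} there is an $\e_2=\e_2(d,q)>0$ with
\begin{equation}\label{wsmall}
\|w\|_{L^{q_0}(M\times I_j)}\lesssim h^{-1/q_0+\e_2}.
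\end{equation}

We next show that
\begin{equation}\label{narrow}
\|\mathcal M\|_{X(I)}\lesssim\cS(T).
\end{equation}
Let $A_\nu$ be as in Lemma \ref{beam} and let $u_\nu=SA_\nu f^\flat$, so that $u=\sum u_\nu+O(h^\infty)$. By Lemma \ref{prop}, $u_\nu(t)=\tilde A_\nu u_\nu(t)+O(h^\infty)$, where $\tilde A_\nu\in\Psi_\delta$ is microsupported within $2h^\delta$ of $\Phi_tK_\nu$.

Fix $x$, $t$ and $\alpha$. Then $(B_\alpha(t)u_\nu(t))(x)$ is negligible unless the microsupports of $B_\alpha(t)$ and $\tilde A_\nu$ meet over $x$. In that case $K_\nu$ meets a set which is independent of $\nu$ and has diameter $O(\Lambda h^\delta)\le h^{1/2-3\sigma}$. Only $O(1)$ indices $\nu$ have this property.

Let $\mathcal K$ be the operator with kernel $h^{(\delta-1)d}(1+h^{\delta-1}d_g(x,y))^{-d-1}$, which is uniformly bounded on $L^q$. By \eqref{kernel} and the above,
\[
\mathcal M\lesssim\max_\nu\mathcal K|u_\nu|+O(h^\infty)\le\Bigl(\sum_\nu(\mathcal K|u_\nu|)^2\Bigr)^{1/2}+O(h^\infty).
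\]
Since $p,q\ge2$, Minkowski's inequality, Lemma \ref{beam} and \eqref{orth} now give \eqref{narrow}.

If $p>2$, we interpolate \eqref{wsmall} with the bounds that $w\le|u|$ provides, as in the proof of \eqref{refined}. This shows that $\|w\|_{X(I_j)}$ is bounded by a fixed positive power of $h$. Summing over $j$ gives $\|w\|_{X(I)}\lesssim1$, and \eqref{goal} follows.

\medskip\noindent{\bf 2.4. The endpoint: height decomposition.}
Now let $p=2$, so that $q=2d/(d-2)>q_0$ and $M$ has no conjugate points. Fix $0<b<\e_2q_0/(2q)$ and put
\[
H=h^{-d/4-b},\qquad A_+=\{(x,t)\in M\times I:|u|>H\}.
\]
Off $A_+$ we have $|u|\le C\mathcal M+\min(w,H)$. By H\"older's inequality in time and \eqref{wsmall},
\[
\|\min(w,H)\|_{L^2_tL^q_x(M\times I_j)}\le H^{1-q_0/q}\|w\|_{L^{q_0}(M\times I_j)}^{q_0/q}\lesssim h^{-1/2+b}.
\]
Together with \eqref{narrow}, this gives the desired bound off $A_+$.

Let $Y=\|\1_{A_+}u\|_{L^2_tL^q_x}$. Choose $G$ supported in $A_+$ with $\|G\|_{L^2_tL^{q'}_x}=1$ and $\langle u,G\rangle=Y$. Then
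\[
\|G\|_{L^1_{t,x}}\le\|\1_{A_+}\|_{L^2_tL^q_x}\le Y/H .
\]
We have $Y^2\le\|S^*G\|_2^2$. Split $G$ according to the intervals $I_j$, and use \eqref{local} for the diagonal terms and Lemma \ref{disp} for the others. This yields
\[
Y^2\lesssim h^{-1}+h^{-d/2-b}\|G\|_{L^1_{t,x}}^2\le h^{-1}+h^bY^2 .
\]
So $Y\lesssim h^{-1/2}$ for small $h$, which completes the proof of \eqref{goal}. The lower bound in Theorem \ref{thm4} is proved at the end of Section 4.

\section{Proof of Proposition \ref{locprop}}

We may take $J=[0,1]$. By a finite partition of unity it suffices to treat $U(t)\psi u(0)$, where $\psi$ is supported in a unit ball. We work in normal coordinates about its center, and fix a cutoff $\tilde\psi$ equal to one near $\operatorname{supp}\psi$.

Let $\mathcal F_h$ be the unitary semiclassical Fourier transform. For $G$ supported in a fixed bounded set, the WKB construction \cite[\S2]{BGT} gives $U(t)\tilde\psi\mathcal F_h^{-1}G=EG+O(h^\infty)\|G\|_2$ for $|t|\le2$. Here
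\[
EG(t,x)=h^{-d/2}\int e^{i\phi(t,x,\zeta)/h}a(t,x,\zeta;h)G(\zeta)\,d\zeta ,
\]
the amplitude is bounded in $C^\infty$ and has bounded support in $x$, and $\phi$ generates $\Phi_t$. By our normalization of the metric, $\phi$ is close in $C^5$ to $\phi_0=x\cdot\zeta-t|\zeta|^2/2$.

We use the following case of Lee's theorem \cite[Theorem 1.1]{Lee}. Let $\Psi(t,x,\zeta)$ be a real phase which is sufficiently close to $\phi_0$ in $C^3$ for $|t|,|x|,|\zeta|\le2$. Let $a_1,a_2$ be smooth amplitudes supported in this region, with $\zeta$-supports in $B(0,1/10)$ and $B(\omega,1/10)$, where $|\omega|=1$. Then $T_iF=\int e^{i\mu\Psi}a_iF\,d\zeta$ satisfy
\begin{equation}\label{lee}
\|T_1F_1\,T_2F_2\|_{L^{q_1/2}(\R^{d+1})}\le C\mu^{-2(d+1)/q_1+\e}\|F_1\|_2\|F_2\|_2,\qquad\mu\ge1 .
\end{equation}
The constant depends only on $\e$ and on bounds for finitely many derivatives of $\Psi$ and $a_i$. For $\phi_0$, Lee's hypotheses reduce to the separation of the supports, and they persist under $C^3$-small perturbations.

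\begin{lemma}\label{bil}
Let $|\zeta_1-\zeta_2|=\theta$ with $h^\delta\lesssim\theta\lesssim1$, and let $G_i$ be supported in $B(\zeta_i,\theta/100)$. Then
\[
\int_0^1\!\!\int|EG_1\,EG_2|^{q_1/2}\,dxdt\lesssim h^{-\e}\,(\theta/h)^{dq_1/2-d}\,h\theta^{-2}\,\bigl(\|G_1\|_2\|G_2\|_2\bigr)^{q_1/2}.
\]
\end{lemma}

\begin{proof}
The map $x\mapsto y=\partial_\zeta\phi(t,x,\zeta_1)$ is close to a translation. Cover the domain by boundedly overlapping tubes $|y-y_0|\le\theta$. On one of them put $y=y_0+\theta x'$ and $\zeta=\zeta_1+\theta\zeta'$. By Taylor's formula,
\[
\phi(t,x,\zeta)=\phi(t,x,\zeta_1)+\theta y_0\cdot\zeta'+\theta^2\Psi,
\]
where
\[
\Psi=x'\cdot\zeta'+\int_0^1(1-s)\langle\phi''_{\zeta\zeta}(t,x,\zeta_1+s\theta\zeta')\zeta',\zeta'\rangle\,ds .
\]
As functions of $(t,x',\zeta')$, these phases are bounded in $C^\infty$ and close to $\phi_0$ in $C^3$.

Insert in $EG_i$ a smooth cutoff adapted to $B(\zeta_i,\theta/10)$ which equals one on the support of $G_i$. Since $\theta^2/h\gtrsim h^{2\delta-1}$, integration by parts in $\zeta$ shows that on the tube we may replace $\mathcal F_h^{-1}G_i$ by its restriction $g_i$ to $B(y_0,C\theta)$, with error $O(h^\infty)\|G_i\|_2$.

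Now apply \eqref{lee} with $\mu=\theta^2/h$. The integral over the tube is at most
\[
Ch^{-\e}(\theta/h)^{dq_1/2}\,\theta^d\,(h/\theta^2)^{d+1}\bigl(\|g_1\|_2\|g_2\|_2\bigr)^{q_1/2}.
\]
Since $q_1\ge2$, we can sum over $y_0$ by the Cauchy--Schwarz inequality.
\end{proof}

Fix a large integer $n$, and a power of two $R$ with $R^{-n}\approx h^\delta$. For $0\le k\le n$, divide $[-4,4)^d$ into cubes $Q$ of side $\theta_k=8R^{-k}$, said to be of level $k$. Let $\chi_\alpha(\zeta)$ be smooth bump functions, supported in the doubles of the cubes $\alpha$ of level $n$, whose sum is one for $|\zeta|\le3$. Put
\[
\chi_Q=\sum_{\alpha\subset Q}\chi_\alpha,\qquad B_Q(t)=U(t)\tilde\psi\chi_Q(hD)\psi U(-t),\qquad u_Q=B_Q(t)u(t).
\]
Up to $O(h^\infty)$ we have $u_Q=EG_Q$, where $G_Q=\chi_Q\mathcal F_h(\psi u(0))$. For the cube of level zero this function is $U(t)\psi u(0)$. At each level $\sum_Q\|G_Q\|_2^2\lesssim1$.

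By Egorov's theorem, the $B_Q(t)$ form a bounded family in $\Psi_\delta$, microsupported in $\{(x,\partial_x\phi(t,x,\zeta)):\zeta\in\operatorname{supp}\chi_Q\}$. So the operators of level $n$ have the properties required of the $B_\alpha$. Moreover, by \eqref{kernel}, $u_Q(t,x)$ depends only on the values of $u(t)$ in $B(x,\rho)$, up to $O(h^\infty)$. Hence at level $k$
\begin{equation}\label{sup}
|u_Q|\lesssim(\theta_k/h)^{d/2}\cN_\rho(u,J).
\end{equation}

Call two cubes of level $k$ \emph{separated} if they have the same parent and their centers are at distance at least $100\sqrt d\,\theta_k$. At a given point, let $Q^*$ be the child of $Q$ for which $|u_{Q^*}|$ is largest. Only $O(1)$ children are not separated from $Q^*$, and every child $Q'$ satisfies $|u_{Q'}|\le|u_{Q'}u_{Q^*}|^{1/2}$. Thus
\[
|u_Q|\le C\max_{Q'\subset Q}|u_{Q'}|+R^d\max_{Q',Q''\text{ separated}}|u_{Q'}u_{Q''}|^{1/2}.
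\]
Iterating this $n$ times gives \eqref{split}, with constants depending on $n$ but not on $h$, and with
\[
w^{q_0}\lesssim R^{dq_0}\sum_{k=1}^n\ \sum_{Q',Q''\text{ separated}}|u_{Q'}u_{Q''}|^{q_0/2}+O(h^\infty).
\]
We may replace $w$ by $\min(w,|u|)$.

For a separated pair, let $\theta\ge\theta_k$ be the distance between the centers. Since $dq_0/2-d=2$, Lemma \ref{bil} and \eqref{sup} give
\[
\iint|u_{Q'}u_{Q''}|^{q_0/2}\lesssim h^{-1-\e}\,\cN_\rho^{q_0-q_1}\bigl(\|G_{Q'}\|_2\|G_{Q''}\|_2\bigr)^{q_1/2}+O(h^\infty).
\]
Each cube belongs to at most $R^d$ pairs, and $q_1\ge2$. Therefore
\[
\iint w^{q_0}\lesssim R^{dq_0+d}h^{-1-\e}\cN_\rho^{q_0-q_1}.
\]
As $R\approx h^{-\delta/n}$, this proves \eqref{broad} when $n$ is large. \qed

\section{Long-time estimates}

\begin{proof}[Proof of Lemma \ref{prop}]
Let $t_k=kt/n$, where $|t|\le n\le T+1$. Let $r=h^\delta/(10n\Lambda)$, and let $K^l$ be the $lr$-neighborhood of $K$. The set $\Phi_{t_k}K^{2k+1}$ is at distance at least $r/\Lambda$ from the complement of $\Phi_{t_k}K^{2k+2}$. So, with $\delta'=\delta+4\eta<1/2$, there is a bounded family $a_k\in S_{\delta'}$, $0\le a_k\le1$, with $a_k=1$ on $\Phi_{t_k}K^{2k+1}$ and $\operatorname{supp}a_k\subset\Phi_{t_k}K^{2k+2}$.

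By Egorov's theorem, $(I-\Op(a_{k+1}))U(t/n)\Op(a_k)=O(h^\infty)$ uniformly in $k$. Thus the numbers $e_k=\|(I-\Op(a_k))U(t_k)A\|_{2\to2}$ satisfy
\[
e_0=O(h^\infty),\qquad e_{k+1}\le(1+Ch^{1/2-\delta'})e_k+O(h^\infty).
\]
For small $\eta$ we have $nh^{1/2-\delta'}\le1$, so $e_n=O(h^\infty)$. The support of $a_n$ lies within $h^\delta/2$ of $\Phi_tK$, and both assertions follow. All frequencies involved are $O(h^{-1})$, so these $L^2$ bounds also control the kernels.
\end{proof}

\begin{proof}[Proof of Lemma \ref{refocus}]
Put $r=h^{1/2-\sigma/2}$ and $\delta=1/2-\sigma/4$, so that $\Lambda h^\delta\ll r$. In normal coordinates at $x_0$, let
\[
\Omega_k=\{\xi:\ 1/k\le|\xi|\le k,\ \ d_g(\exp_{x_0}(t\xi),x_1)\le kr\}.
\]
There is a function $0\le m(\xi)\le1$, satisfying the $S_\delta$ bounds, which equals one on $\Omega_3$ and is supported in $\Omega_4$. Let $\psi_i$ be a bump function adapted to $B(x_i,h^\delta)$ which equals one on $B(x_i,h^\delta/2)$. For $\phi$ supported in $B(x_0,\rho_0)$, write
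\[
\phi=\psi_0\,m(hD)\phi+\psi_0(1-m(hD))\psi_0\phi .
\]
The flow $\Phi_t$ maps the microsupport of $\chi(hP)\psi_0(1-m(hD))\psi_0$ to points lying over the complement of $B(x_1,2r)$. By Lemma \ref{prop}, the second term contributes $O(h^\infty)$ on the support of $\psi_1$. So it suffices to show that
\begin{equation}\label{pp}
\int_{\Omega_4}|\mathcal F_h\phi|^2\lesssim h^{\sigma/2}\|\phi\|_2^2 .
\end{equation}

A geodesic segment of length one is minimizing, so it spends time at most $8r$ in $B(x_1,4r)$. Since $|t|\ge1$, it follows that each ray from the origin meets $\Omega_4$ in a set of length $O(r)$. Tile $\R^d$ by cubes $Q$ of side $h/\rho_0=h^{1/2-\sigma}$. Using polar coordinates, we get
\[
|\Omega_4\cap Q|\lesssim\frac{r}{h^{1/2-\sigma}}|Q|=h^{\sigma/2}|Q| .
\]
Because $\phi$ is supported in a ball of radius $\rho_0$, the Plancherel--P\'olya inequality gives $\sum_Q|Q|\sup_Q|\mathcal F_h\phi|^2\lesssim\|\phi\|_2^2$. This proves \eqref{pp}.
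\end{proof}

\begin{proof}[Proof of Lemma \ref{disp}]
Along a unit speed geodesic, let $Y''+\cR Y=0$ with $Y(0)=0$ and $Y'(0)=I$. As there are no conjugate points, $Y'Y^{-1}$ is a symmetric solution of the Riccati equation on $(0,\infty)$. By comparison it is uniformly bounded on $[1/4,\infty)$; see \cite{Eb}. So for $1/4\le s\le4T$,
\[
|v|\lesssim\Lambda(|Y(s)v|+|Y'(s)v|)\lesssim\Lambda|Y(s)v| .
\]
Hence the Jacobian of $\xi\mapsto\exp_y(t\xi)$ is at least $c\Lambda^{-d}$ for $1/4\le|\xi|\le4$.

The exponential map is a diffeomorphism onto the universal cover, where balls of radius $4T+1$ have volume $O(\Lambda^C)$. So each point of $M$ has $O(\Lambda^C)$ preimages with $|\xi|\le4$. The area formula gives
\begin{equation}\label{area}
\bigl|\{\xi\in T_y^*M:\ \tfrac14\le|\xi|\le4,\ \ d_g(\exp_y(t\xi),x)\le r\}\bigr|\lesssim\Lambda^Cr^d .
\end{equation}

Let $A_\nu$ be a partition at scale $h^\delta$, where $\delta=1/2-b/(2d)$; we may assume $b<1$. By Lemma \ref{prop},
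\[
U(t)\chi(hP)=\sum_\nu\tilde A_\nu U(t)A_\nu\chi(hP)+O(h^\infty),
\]
where $\tilde A_\nu\in\Psi_\delta$ is microsupported in a ball of radius $O(\Lambda h^\delta)$ containing $\Phi_tK_\nu$. By \eqref{kernel}, the kernel of each term is $O(\Lambda^{d/2}h^{(\delta-1)d})$.

At $(x,y)$ a term is negligible unless $K_\nu$ meets $T_y^*M$ and $\Phi_tK_\nu$ lies within $O(\Lambda h^\delta)$ of $T_x^*M$. Each such $\nu$ gives a ball of radius $h^\delta$ inside the set in \eqref{area}, with $r=C\Lambda h^\delta$, and these balls have bounded overlap. So there are $O(\Lambda^C)$ such terms, and the kernel is $O(\Lambda^Ch^{-d/2-b/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{beam}]
This is the usual Gaussian beam approximation; compare \cite{CR,Bl}. Let the center of $K_\nu$ have length $r\approx1$, and let $\gamma$ be the unit speed geodesic that it determines. In Fermi coordinates $y=(y',y_d)$ along $\gamma$ we have $\Delta_g=g^{ij}\partial_i\partial_j+b^j\partial_j$, where, uniformly along $\gamma$,
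\[
g^{ij}=\delta^{ij}+O(|y'|^2),\qquad g^{dd}=1+\langle\cR(y_d)y',y'\rangle+O(|y'|^3),\qquad b^j=O(|y'|).
\]
Fix $\psi\in C_0^\infty(B(0,1))$ equal to one near the origin. For a function $v(t,z)$ put
\[
\mathcal Tv(t,y)=h^{-d/4}e^{i(ry_d-r^2t/2)/h}\,\psi(h^{1/2}z)\,v(t,z),\qquad z=h^{-1/2}(y-rte_d).
\]
For each $t$ this is supported in a single coordinate ball, so it defines a function on $M$. Moreover $\|\mathcal Tv(t)\|_q\lesssim h^{-1/p}\|v(t)\|_q$.

Let $v$ solve \eqref{model} with $\cR(t)$ replaced by $r^2\cR(rt)$. By parabolic scaling,
\[
\|v\|_{L^p_tL^q_z(\R^d\times[0,T])}\le\cS(rT)\|v(0)\|_2\lesssim\cS(T)\|v(0)\|_2 .
\]
Write $\|v\|_\Sigma=\sum_{|a|+|b|\le3}\|z^a\partial_z^bv\|_2$, and substitute $\mathcal Tv$ into the Schr\"odinger equation. The terms of order $h^{-1}$ and $h^{-1/2}$ cancel, and those of order one cancel by the equation for $v$. The expansions above then give
\begin{equation}\label{resid}
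\bigl\|(i\partial_t+\tfrac h2\Delta_g)\mathcal Tv(t)\bigr\|_2\lesssim h^{1/2}\|v(t)\|_\Sigma\lesssim h^{1/2}\Lambda^3\|v(0)\|_\Sigma .
\end{equation}
The last step holds because conjugation by the propagator of a quadratic Hamiltonian transforms $(z,D_z)$ exactly by the classical linear flow.

Choose $v(0)$ so that $\mathcal Tv(0)=A_\nu f+O(h^\infty)\|f\|_2$ and $\|v(0)\|_2\lesssim\|A_\nu f\|_2$. The operators $z_j$ and $D_{z_j}$ correspond to $h^{-1/2}y_j$ and $h^{-1/2}(hD_{y_j}-r\delta_{jd})$. Their symbols are $O(h^{-3\sigma})$ on the double of $K_\nu$. Inserting a microlocal cutoff to this double, we get
\[
\|v(0)\|_\Sigma\lesssim h^{-9\sigma}\|A_\nu f\|_2+O(h^\infty)\|f\|_2 .
\]
Since $1/2-9\sigma=1/5$, Duhamel's formula, \eqref{local} and \eqref{resid} give
\[
\|SA_\nu f-\beta(hP)\mathcal Tv\|_{X([0,T])}\lesssim T^{1+1/p}\Lambda^3h^{1/5}\|A_\nu f\|_2+O(h^\infty)\|f\|_2 .
\]
By \eqref{kernel}, $\beta(hP)$ is uniformly bounded on $L^q$, and the lemma follows.
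\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm4}]
Fix $T$, a geodesic, and a solution $v$ of \eqref{model} with Schwartz data. Take $r=1$ and $f=\mathcal Tv(0)$. As $h\to0$ we have $\|f\|_2\to\|v(0)\|_2$ and $\|(h^2P^2-1)f\|_2\to0$. Since $\beta(1)=1$, it follows that $\|\beta(hP)f-f\|_2\to0$. By \eqref{resid},
\[
\sup_{0\le t\le T}\|S(t)f-\mathcal Tv(t)\|_2\to0 .
\]
So in the variables $(t,z)$, after the phase and the factor $h^{-d/4}$ are removed, $Sf$ converges to $v$ in $L^2_{\rm loc}$. By lower semicontinuity,
\[
\liminf_{h\to0}\|Sf\|_{X([0,T])}\ge\|v\|_{L^p_tL^q_z(\R^d\times[0,T])}.
\]
We finish by taking the supremum over $v$ and the geodesic.
\end{proof}

\section{Proof of Proposition \ref{modelprop}}

Let $\mathcal U(t,s)$ be the propagator of \eqref{model}. Let $A(t,s)$ solve $\partial_t^2A+\cR(t)A=0$, with $A=0$ and $\partial_tA=I$ at $t=s$. When $A(t,s)$ is invertible, the kernel of $\mathcal U(t,s)$ has constant modulus $(2\pi)^{-d/2}|\det A(t,s)|^{-1/2}$; see \cite[Chapter 4]{Fo}. Hence
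\begin{equation}\label{mehler}
\|\mathcal U(t,s)\|_{q'\to q}\le|\det A(t,s)|^{-(\frac12-\frac1q)},\qquad2\le q\le\infty .
\end{equation}

\medskip\noindent{\bf 5.1. No conjugate points.}
We use a form of the lens transform; compare \cite{Ca,Zh}. Suppose that $Y(t)=A(t,-1)$ is invertible on $[0,T]$. Reduction of order gives
\[
A(t,s)=Y(t)\int_s^t(Y^{\top}Y)^{-1}(t')\,dt'\ Y(s)^{\top}.
\]
Put $\mu(t)=|\det Y(t)|^{1/d}$ and $\tau(t)=\int_0^t\mu^{-2}$. By Minkowski's inequality for determinants of positive matrices,
\[
|\det A(t,s)|\ge\mu(t)^d\mu(s)^d\,|\tau(t)-\tau(s)|^d .
\]
Define unitary operators by $W(\tau(t))F(z)=\mu(t)^{d/2}(\mathcal U(t,0)F)(\mu(t)z)$. By \eqref{mehler},
\[
\|W(\tau)W(\tau')^*\|_{1\to\infty}\le|\tau-\tau'|^{-d/2}.
\]
The Keel--Tao theorem \cite{KT} now gives $\|WF\|_{L^p_\tau L^q_z}\le C_{d,q}\|F\|_2$ for all admissible pairs. Finally,
\[
\|W(\tau)F\|_q^p\,d\tau=\mu^2\|\mathcal U(t,0)F\|_q^p\,\mu^{-2}\,dt .
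\]
So $\cS(T)\le C_{d,q}$ if there are no conjugate points. The same argument shows that $\cS(1)\lesssim1$ on any manifold normalized as in Section 2.

\medskip\noindent{\bf 5.2. General manifolds.}
We have $A=\operatorname{diag}(A_\perp,t-s)$ and $\cR=\operatorname{diag}(\cR_\perp,0)$. Put $k(t,s)=|\det A_\perp(t,s)|^{-1/(d-1)}$.

\begin{lemma}\label{twotime}
If $E$ and $F$ are subsets of two unit intervals, then, uniformly in the intervals and the geodesic,
\[
|\{(t,s)\in E\times F:\ k(t,s)>\mu\}|\lesssim\mu^{-1}(|E||F|)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $B(t,s)$ solve the transverse Jacobi equation in $t$, with $B=I$ and $\partial_tB=0$ at $t=s$. Then $\partial_sA_\perp=-B$ and $\partial_sB=A_\perp\cR_\perp(s)$. These relations and the Wronskian identities show that, where $\det A_\perp\neq0$, the matrix $N=A_\perp^{-1}B$ is symmetric and
\[
\partial_tN=-A_\perp^{-1}(A_\perp^{-1})^{\top},\qquad\partial_sN=N^2+\cR_\perp(s).
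\]
By the Sturm separation theorem for Jacobi fields \cite{Ly}, $\det A_\perp$ has $O(1)$ zeros in any unit interval of either variable when the other is fixed. Let $L>0$.

Fix $t$. If $L$ is large and $\|N(t,s)\|>L$, then Riccati comparison shows that $N(t,\cdot)$ blows up within distance $2/L$ of $s$. Thus
\[
|\{s\in F:\|N(t,s)\|>L\}|\lesssim1/L .
\]
This bound is trivial for bounded $L$.

Now fix $s$. Between consecutive zeros of $\det A_\perp$, the function $\operatorname{tr}\arctan(N/L)$ is decreasing in $t$, and its variation is at most $(d-1)\pi$. Where $\|N\|\le L$, its derivative has modulus at least
\[
(2L)^{-1}\operatorname{tr}\bigl(A_\perp^{-1}(A_\perp^{-1})^{\top}\bigr)\ge(2L)^{-1}k^2 .
\]
Therefore $|\{t\in E:k>\mu,\ \|N\|\le L\}|\lesssim L/\mu^2$.

The set in the lemma thus has measure $O(|E|/L+|F|L/\mu^2)$. We choose $L=\mu(|E|/|F|)^{1/2}$.
\end{proof}

Let $a=2(d-1)/(dp)$, so that $a<1$. Integrating in $\mu$, we get from the lemma that
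\[
\iint_{E\times F}k^a\lesssim(|E||F|)^{1-a/2}.
\]
Since $1-a/2>1/p'$, a decomposition into level sets shows that the kernel $k^a$ is bounded from $L^{p'}$ of one unit interval to $L^p$ of another. By \eqref{mehler},
\[
\|\mathcal U(t,s)\|_{q'\to q}\le|t-s|^{-2/(dp)}k(t,s)^a .
\]
Consider the operator $G\mapsto\int\mathcal U(t,s)G(s)\,ds$ from $L^{p'}_sL^{q'}_z$ to $L^p_tL^q_z$. Its block from $[l,l+1]$ to $[j,j+1]$ has norm $O((1+|j-l|)^{-2/(dp)})$. This follows from the above when $|j-l|\ge2$, and from $\cS(1)\lesssim1$ otherwise. By the $TT^*$ argument and Young's inequality on $\mathbb Z$,
\[
\cS(T)^2\lesssim\Bigl(\sum_{|j|\le T}(1+|j|)^{-1/d}\Bigr)^{2/p}\lesssim T^{\frac2p(1-\frac1d)}.
\]

On the unit sphere $\cR_\perp=I$. Take $v(0,z)=T^{-1/4}e^{-|z'|^2/2-z_d^2/(2T)}$. The factor in $z'$ is stationary, and the factor in $z_d$ has width $\approx T^{1/2}$ for $0\le t\le T$. So $\|v(t)\|_q\approx T^{-1/(dp)}$ on this interval, which gives the reverse inequality. \qed

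\section{Proof of Theorem \ref{thm3}}

We construct a wave packet which travels along a hyperbolic closed geodesic without spreading. On a surface of revolution, the quasi-eigenvalues attached to such a geodesic are quadratic in the angular momentum $m$, and this causes the dispersion exploited above. We place many such geodesics side by side. Each acts as a partial reflector, and the phases between them can be tuned so that the quasi-eigenvalues become \emph{affine} in $m$. Cancelling dispersion by a chain of reflectors is a familiar idea in optical filter design. The behavior of solutions near the top of a barrier is classical; see \cite{CP,Ol}.

\begin{proposition}\label{chain}
Let $0<\kappa<1/4$, let $J$ be an open interval, and let $\mathcal O$ be a neighborhood of zero in $C_0^\infty(J)$. There are $V_*\in(0,1)$ and $L\in\mathbb N$ such that, for every large multiple $\la$ of $L$, we can find $V\in1+\mathcal O$ and real functions
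\[
\psi_m\in C_0^\infty(J),\qquad m=\la+Lj,\quad j\in\mathbb Z,\quad|j|\le\la^{1/2-2\kappa},
\]
with the following properties. If $E_m=V_*(2\la m-\la^2)$, then
\[
\|(-\partial_s^2+m^2V-E_m)\psi_m\|_2\lesssim1,\qquad\|\psi_m\|_2^2\lesssim\log\la .
\]
Moreover, $\psi_m\gtrsim\la^{1/4}$ on an interval of length $\approx\la^{-1/2}$ which is independent of $m$. The constants do not depend on $\la$.
\end{proposition}

\medskip\noindent{\bf 6.1. The potential and its transfer matrices.}
Fix an integer $N\ge1/\kappa$. Choose $V^0\in1+\mathcal O$, $V_*\in(0,1)$, $\omega>0$ and points $s_0<\dots<s_{2N+1}$ in $J$ such that:
\begin{itemize}
\item $V^0=V_*$ at these points, and $V^0<V_*$ in the wells $(s_i,s_{i+1})$;
\item $V^0$ is affine with nonzero slope near $s_0$ and near $s_{2N+1}$;
\item $V^0=V_*-\omega^2(s-s_i)^2$ near $s_i$, for $1\le i\le2N$.
\end{itemize}
This is possible, since these properties survive when $V^0-1$ is multiplied by a small positive constant.

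By adding small multiples of fixed bump functions in the middle of the wells, we can prescribe the actions
\[
\mathcal A_i=\int_{s_i}^{s_{i+1}}(V_*-V)^{1/2}\,ds,\qquad0\le i\le2N,
\]
freely near their values $\mathcal A_i^0$ for $V^0$. In particular we may assume that $L\mathcal A^0_i\in2\pi\mathbb Z$ for some integer $L$. Our $V$ will be such a perturbation of $V^0$.

Put $\ell=\la^{1/2-\kappa}$, and write $m=\la+L\ell x$ with $|x|\le1$. The equation $(-\partial_s^2+m^2V-E_m)\psi=0$ becomes
\begin{equation}\label{ode}
\psi''+\bigl(m^2(V_*-V)+2m\omega\e\bigr)\psi=0,\qquad\e=-\frac{V_*(m-\la)^2}{2m\omega}.
\end{equation}
Here $\e$ and all its $x$-derivatives are $O(\la^{-2\kappa})$. We identify $\mathbb C$ with $\R^2$, and write $R(\varphi)$ for the rotation by $\varphi$. The asymptotics below can be found in \cite[Chapters 6, 7 and 11]{Ol}.

Near $s_i$, $1\le i\le2N$, put $y=(m\omega)^{1/2}(s-s_i)$ and $\psi=(m/\omega)^{1/4}Z(y)$. Then \eqref{ode} is Weber's equation $Z''+(y^2+2\e)Z=0$. Its real solutions satisfy
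\begin{equation}\label{weber}
Z(y)=|y|^{-1/2}\Bigl(\operatorname{Re}\bigl(c_\pm e^{\pm i(y^2/2+\e\log|y|)}\bigr)+O(|c_\pm|y^{-2})\Bigr),\qquad y\to\pm\infty,
\end{equation}
with the corresponding formula for $Z'$. We have $c_+=\mathsf M(\e)c_-$, where $\mathsf M(\e)$ is smooth in $\e$. It lies in $SL_2(\R)$ because Wronskians are constant.

For $\e=0$ the even and odd solutions are $|y|^{1/2}J_{-1/4}(y^2/2)$ and $\operatorname{sgn}(y)|y|^{1/2}J_{1/4}(y^2/2)$. By the asymptotics of Bessel functions, $\mathsf M(0)$ sends $e^{i\pi/8}$ to $e^{-i\pi/8}$ and $-e^{3i\pi/8}$ to $e^{-3i\pi/8}$. So $\mathsf M(0)$ is not a rotation. By the singular value decomposition, there is a matrix $D=\operatorname{diag}(\mu,\mu^{-1})$ with $\mu>1$ such that both $D$ and $D^{-1}$ have the form $R(\varphi)\mathsf M(0)R(\varphi')$.

On a compact subinterval of a well, the Liouville--Green approximation gives
\[
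\psi=(V_*-V)^{-1/4}\operatorname{Re}\Bigl(c\exp i\!\int^s\bigl(m(V_*-V)^{1/2}+\omega\e(V_*-V)^{-1/2}\bigr)\Bigr)+O(|c|/m),
\]
with the corresponding formula for $\psi'/m$. Near $s_0$ and $s_{2N+1}$, \eqref{ode} is Airy's equation. Normalize the solutions which decay outside the wells to have $|c|=1$. With the phase measured from the turning point, they have $c=e^{-i\pi/4}$ and $c=e^{i\pi/4}$ respectively, again up to $O(1/m)$.

We match these formulas at a fixed small distance from the $s_i$, where the relative error in \eqref{weber} is also $O(1/m)$. Up to such errors, crossing the $i$-th well rotates the coefficient by
\[
\Theta_i=m\mathcal A_i+\e(b_i\log m+b_i').
\]
Here $b_i\in\{\frac12,1\}$, and $b_i'$ depends continuously on the actions but not on $m$. Put
\[
\mathsf G=R(-\tfrac\pi4)R(\Theta_{2N})\,\mathsf M(\e)\,R(\Theta_{2N-1})\cdots\mathsf M(\e)\,R(\Theta_0)R(-\tfrac\pi4).
\]
Suppose that
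\begin{equation}\label{match}
\arg(\mathsf G\,1)=O(1/\la).
\end{equation}
Then, in the middle of the last well, the solution decaying at $s_0$ differs from a bounded multiple of the solution decaying at $s_{2N+1}$ by $O(1/\la)$, and their derivatives differ by $O(1)$.

Glue the two by a fixed partition of unity, and cut off the exponentially small tails. This produces $\psi_m\in C_0^\infty(J)$ with $\|(-\partial_s^2+m^2V-E_m)\psi_m\|_2\lesssim1$. All the coefficients $c$ have modulus $\approx1$. So \eqref{weber} and the Airy asymptotics give $\|\psi_m\|_2^2\lesssim\log\la$.

\medskip\noindent{\bf 6.2. Tuning the phases.}
For $a=(a_0,\dots,a_N)$ near zero, consider
\[
G(x,a)=R(a_0)\prod_{k=1}^NR(-kx-\tfrac\pi8)\,D^{-1}R(a_k)D\,R(kx+\tfrac\pi8),\qquad\vartheta(x,a)=\arg(G(x,a)1).
\]
Then $G(x,0)=I$. At $a=0$ we have $\partial_{a_0}\vartheta=1$ and, for $1\le k\le N$,
\[
\partial_{a_k}\vartheta=\frac{\mu^2+\mu^{-2}}2+\frac{\mu^2-\mu^{-2}}2\cos\bigl(2kx+\tfrac\pi4\bigr).
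\]
For $n\ge1$, the $n$-th derivative of $\cos(2kx+\frac\pi4)$ at $x=0$ is $(2k)^n\cos(\frac\pi4+\frac{n\pi}2)$, and the last factor is never zero. By the Vandermonde determinant, the map
\begin{equation}\label{jet}
a\mapsto\bigl(\partial_x^n\vartheta(0,a)\bigr)_{n=0}^N,
\end{equation}
which vanishes at $a=0$, has invertible differential there.

Expressing $D^{\pm1}$ through $\mathsf M(0)$, we can write
\[
G(x,a)=R(-\tfrac\pi4)R(\varphi_{2N}+\varsigma_{2N}x)\,\mathsf M(0)\cdots\mathsf M(0)\,R(\varphi_0+\varsigma_0x)R(-\tfrac\pi4),
\]
where the $\varsigma_i$ are constants and the $\varphi_i$ are affine in $a$. Let $n_i$ be an integer nearest to $\varsigma_i\la/(2\pi L\ell)$, and choose $V$ so that
\[
\mathcal A_i=\mathcal A_i^0+\frac{2\pi n_i+\varphi_i(a)}\la=\mathcal A_i^0+O(1/\ell).
\]
For large $\la$ this $V$ lies in $1+\mathcal O$. If $m=\la+L\ell x$ is a multiple of $L$, then modulo $2\pi$
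\[
\Theta_i\equiv\varphi_i(a)+\frac{L\ell(2\pi n_i+\varphi_i(a))}\la\,x+\e(b_i\log m+b_i').
\]
The right side makes sense for all real $|x|\le1$. As $\la\to\infty$ it converges to $\varphi_i(a)+\varsigma_ix$, with all $x$-derivatives and uniformly in $a$.

Using the right side in place of $\Theta_i$, we extend $\arg(\mathsf G\,1)$ to a function $\vartheta_\la(x,a)$. It is continuous in $a$, together with its $x$-derivatives, and it converges to $\vartheta$ in the same sense. By Brouwer degree applied to \eqref{jet}, there are $a_\la\to0$ such that $\partial_x^n\vartheta_\la(0,a_\la)=0$ for $0\le n\le N$. With $a=a_\la$, Taylor's theorem gives
\[
|\vartheta_\la(x,a_\la)|\lesssim|x|^{N+1}\le\la^{-1},\qquad|x|\le\la^{-\kappa}.
\]
This is \eqref{match} for all the values of $m$ in Proposition \ref{chain}.

For these $m$, the coefficient $c_-$ at $s_1$ tends uniformly to $e^{i(\varphi_0(0)-\pi/4)}$, and $\e\to0$. So the corresponding functions $Z$ converge locally uniformly to a fixed nonzero solution of $Z''+y^2Z=0$. After a common change of sign, they are bounded below on a fixed interval of $y$. This gives the last assertion of Proposition \ref{chain}. \qed

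\medskip\noindent{\bf 6.3. The metric.}
Choose disjoint intervals $J_k$, $k\ge5$, in a short arc of $\mathbb T=\R/2\pi\mathbb Z$. Apply Proposition \ref{chain} on $J_k$, with $\kappa=1/k$ and a large $\la=\la_k$ chosen below. We obtain potentials $1+v_k$ with $\|v_k\|_{C^k}\le2^{-k}\e_*$, where $\e_*>0$ is as small as we like.

Let $v_*\in C^\infty(\mathbb T)$ be small and equal to $\omega_0^2s^2$ near $s=0$, with $\omega_0>0$. On $\mathbb T^{d-1}_s\times\mathbb T_\theta$, where now $s=(s_1,\dots,s_{d-1})$, define the smooth metric
\[
g=ds^2+V^{-1}d\theta^2,\qquad V(s)=1+\sum_kv_k(s_1)+\sum_{i=2}^{d-1}v_*(s_i).
\]
Then $V^{-1/4}(-\Delta_g)V^{1/4}=-\Delta_s-V\partial_\theta^2+Q(s)$, where $Q$ is bounded independently of the choice of the $\la_k$.

Fix $k$, and let $n\approx\la^{1/2-2\kappa}$ be the number of values of $m$. Let $\psi$ be a cutoff to the set where $v_*$ is quadratic, equal to one near zero. Put
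\[
\tilde u=V^{1/4}\sum_me^{i(m\theta+t\tilde E_m)}\psi_m(s_1)\prod_{i=2}^{d-1}m^{1/4}\psi(s_i)e^{-m\omega_0s_i^2/2},\qquad\tilde E_m=E_m+(d-2)\omega_0m .
\]
Let $f=\tilde u(0)$ and $u=e^{-it\Delta_g}f$. By orthogonality in $\theta$,
\[
\|f\|_2+\la^{-2}\|\Delta_gf\|_2+\|(i\partial_t-\Delta_g)\tilde u(t)\|_2\lesssim(n\log\la)^{1/2}.
\]
Hence $\|f\|_{H^\mu}\lesssim\la^\mu(n\log\la)^{1/2}$ for $0\le\mu\le1$, and $\|u(t)-\tilde u(t)\|_2\lesssim t\,(n\log\la)^{1/2}$.

Since $\tilde E_m$ is affine in $m$, the terms of $\tilde u$ are in phase, at every time $t$, on a $\theta$-interval of length $\approx1/n$. Thus $|\tilde u(t)|\gtrsim n\la^{(d-1)/4}$ on a set $B_t$ of measure $\approx n^{-1}\la^{-(d-1)/2}$. For $0\le t\le c(\log\la)^{-1/2}$ it follows that $\|u(t)\|_{L^2(B_t)}\gtrsim n^{1/2}$. By H\"older's inequality,
\[
\|u(t)\|_q\gtrsim n^{1/2}|B_t|^{-(\frac12-\frac1q)}\gtrsim n^{1/2}\la^{\frac1p-\kappa}.
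\]
Therefore
\[
\|u\|_{L^p_tL^q_x(M\times[0,1])}\ge c_k\,\frac{\la^{\frac1p-\mu-\frac1k}}{\log\la}\,\|f\|_{H^\mu},
\]
where $c_k>0$ is independent of $\la$, $\mu\in[0,1]$, $(p,q)$ and the other $\la_l$. Choose $\la_k\ge k$ so large that $c_k\la_k^{1/k}\ge\log\la_k$. Letting $k\to\infty$ proves the theorem on $\mathbb T^d$.

Finally, all the functions $\tilde u$ are supported in a fixed set of the form $B^{d-1}\times\mathbb T$, and the argument uses the metric only there. Every $d$-manifold contains an embedded copy of a neighborhood of this set. We extend the metric from it in any smooth way, and the same proof applies. \qed

\end{document}
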